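\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Pro}[thm]{Problem}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{The Ricci Flow on Four-Manifolds and Finiteness of Smooth Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that only finitely many closed smooth 4-manifolds carry a Ricci flow which exists for unit time with a given lower bound on the entropy and a given upper bound on the volume. No assumption is made on the curvature. This extends the finiteness theorem of Cheeger and Naber from Einstein metrics to the Ricci flow. The main step is an a priori $L^2$ curvature bound, valid at all times outside a set of small measure. As an application, we show that on certain exotic 4-manifolds, homeomorphic to K\"ahler-Einstein surfaces, every solution to the normalized Ricci flow either becomes singular in finite time or has diameter tending to infinity.
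\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth 4-manifold. A family of metrics $g(t)$ on $M$ is a Ricci flow if
$$
\frac{\partial}{\partial t}g=-2Ric .
$$
Rescaling to constant volume and reparametrizing time, one obtains the normalized Ricci flow. Following Hamilton \cite{Ha}, a solution to the latter is called non-singular if it exists for all time with uniformly bounded curvature. Fang, Zhang and Zhang \cite{FZZ} showed that such a solution forces the Hitchin-Thorpe inequality when the Yamabe invariant $\Y(M)$ is negative; see also \cite{ZZ}. Ishida \cite{Is} then discovered that the existence of such solutions depends on the smooth structure of $M$.

These results need at least a bound on the scalar curvature $R$, and the flow does not supply one. What the flow does preserve is a lower bound on Perelman's entropy \cite{P}. We therefore ask how far the entropy alone restricts the smooth structure. For a space-time point $z=(x,t_z)$ and a time $s=t_z-\tau<t_z$, write the conjugate heat kernel based at $z$ as
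$$
d\nu_{z;s}=K_z\,d\mu_{g(s)},\qquad K_z=(4\pi\tau)^{-2}e^{-f}.
$$
The pointed Nash entropy is $\N_z(\tau)=\int_M f\,d\nu_{z;s}-2$.

\begin{defn}
A Ricci flow $g(t)$, $t\in[0,1]$, is called $Y$-non-collapsed if $\N_z(\tau)\ge -Y$ for all $z$ and all $0<\tau\le t_z$.
\end{defn}

This holds whenever Perelman's entropy of the initial metric satisfies $\boldsymbol\mu(g(0),\tau)\ge-Y$ for $0<\tau\le1$.

For Einstein metrics, the condition amounts to a lower bound on the volume of unit balls. Cheeger and Naber \cite{CN} proved Anderson's conjecture that non-collapsed 4-manifolds with bounded Ricci curvature and diameter fall into finitely many diffeomorphism types. They also obtained an a priori $L^2$ bound for the curvature. For Ricci flows with bounded scalar curvature, the $L^2$ bound is due to Bamler and Zhang \cite{BZ} and to Simon \cite{S}, and finiteness is known as well (see the account in \cite{Fl}). Without curvature assumptions, Bamler \cite{B1,B2,B3} developed a partial regularity theory. Fang and Li \cite{FL} then found the sharp volume estimate for the region of high curvature in dimension 4. Most recently, Fluck \cite{Fl} proved a local finiteness theorem for the Ricci flow on K\"ahler surfaces. He records the general case as open:

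\begin{Pro}\label{Q}
Is the diffeomorphism type of a non-collapsed four-dimensional Ricci flow bounded, in the absence of any curvature or K\"ahler assumption?
\end{Pro}

Our main result answers this affirmatively.

\begin{main}\label{A}
For all $Y,V<\infty$, only finitely many diffeomorphism types of closed 4-manifolds admit a $Y$-non-collapsed Ricci flow $g(t)$, $t\in[0,1]$, with $\vol_{g(t)}\le V$ for all $t$.
\end{main}

The hypotheses at a single time do not bound the topology. Indeed, connected sums of arbitrarily many copies of $S^1\times S^3$ have unit volume Yamabe metrics with Yamabe constant close to that of $S^4$ \cite{K}, and hence with uniformly bounded entropy. It is the existence of the flow for a definite time which gives finiteness. A local version is proved in Theorem \ref{local}.

Theorem \ref{A} comes with the following estimate.

\begin{main}\label{B}
For all $Y,V<\infty$ and $\e>0$, there is a constant $C$ such that every flow as in Theorem \ref{A} satisfies
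$$
\int_M|Rm|^2\,d\mu_{g(t)}\le C
$$
for all $t\in[1/2,1]$ outside a set of measure at most $\e$.
\end{main}

The exceptional set is necessary. For product flows on $S^2\times T^2$ which become extinct just after time 1, even the time integral of the left-hand side has no uniform bound.

Our estimates also remove the curvature assumption from the main theorem of \cite{Is}, at the price of an alternative involving the diameter.

\begin{main}\label{C}
For every natural number $\ell$, there is a simply connected closed topological 4-manifold which has
\begin{itemize}
\item at least $\ell$ smooth structures on which some solution to the normalized Ricci flow converges to an Einstein metric, and
\item infinitely many smooth structures on which every solution to the normalized Ricci flow either becomes singular in finite time or has diameter tending to infinity.
\end{itemize}
\end{main}

Let us explain the difficulty and the main idea. At most times, a non-collapsed flow looks like an orbifold. But a point which looks like the vertex of $\mathbb R^4/\Gamma$ may hide a tiny region in which the flow is far from Ricci-flat and the topology is uncontrolled. Perelman's monotonicity formula need not see this region, since the conjugate heat kernel may be very small there. We show that making the kernel small itself costs entropy. As a result, a region of size $2^{-J}$ with definite Ricci curvature costs an amount of order $1/(J-j)$ at the larger scale $2^{-j}$, whether or not the kernel reaches it. The harmonic series diverges while the entropy is bounded, so such regions can be present only rarely.

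The article is organized as follows. Section \ref{pre} lists the results which we quote. Section \ref{int} proves a weighted integral estimate. Section \ref{heat} proves the lower bound for the heat kernel and deduces the cost just described. Section \ref{cone} counts the conical regions. Section \ref{conc} combines these to show that the Ricci curvature does not concentrate at most times. Theorems \ref{A} and \ref{B} are proved in Section \ref{pfA}, and Theorem \ref{C} in Section \ref{obs}. Section \ref{rem} contains open questions.

\section{Non-Collapsed Solutions to the Ricci Flow}\label{pre}

Until the end of Section \ref{pfA}, we fix a $Y$-non-collapsed flow on $M\times[0,1]$. Positive constants $c,C$ may depend on $Y$. All base points have time at least $1/3$, and all radii are at most $1/20$.

Let $W_1$ be the Wasserstein distance. The function $s\mapsto W_1(\nu_{z;s},\nu_{z';s})$ is non-decreasing \cite[Lemma 2.7]{B1}. Define $d(z,z')$ to be the infimum of the numbers $r\le 1/10$ such that
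$$
|t_z-t_{z'}|\le r^2,\qquad W_1(\nu_{z;s},\nu_{z';s})\le r\quad\text{at }s=\max(t_z,t_{z'})-r^2,
$$
and to be $1/10$ if there is no such number. This is a metric on space-time, and on a time slice it is at most the Riemannian distance. Its balls $B(z,r)$ are comparable to the $P^*$-parabolic balls of \cite{B1} and to the balls of \cite{FL}. A subscript $t$ denotes the time-$t$ slice of a set.

The curvature radius $w(z)$ is the largest $r\le1/10$ such that $|Rm|\le r^{-2}$ on the ordinary parabolic neighborhood $B_{g(t_z)}(x,r)\times([t_z-r^2,t_z+r^2]\cap[0,1])$. It is 1-Lipschitz on time slices. We also put
$$
\Theta_z(r)=r^2\int_M R\,d\nu_{z;t_z-r^2},\qquad
p^\delta_z(r)=\N_z(\delta r^2)-\N_z(r^2/\delta).
$$
For small $\delta$, we call $z$ \emph{$\delta$-pinched at scale $r$} if $r\le\delta$ and $p_z^\delta(r)\le\delta$.

The number $\N_z(\tau)$ is the average over $[0,\tau]$ of Perelman's pointed $\mathcal W$-entropy, which is non-increasing in $\tau$ \cite[Proposition 5.2]{B1}. His monotonicity formula therefore gives
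\begin{equation}\label{mono}
\int_{\delta r^2}^{r^2/2\delta}\tau\int_M\Big|Ric+\nabla^2f-\frac{g}{2\tau}\Big|^2d\nu_z\,d\tau\le p^\delta_z(r),
\end{equation}
and telescoping gives
\begin{equation}\label{tele}
\sum_{2^{-j}\le\delta}p_z^\delta(2^{-j})\le C(\delta).
\end{equation}

We use the following results of Bamler.

\begin{description}
\item[(F1)] We have $R\ge-2/t$ and $K_z\le C\tau^{-2}$. Moreover
$$
\int(|\nabla f|^2+|R|)\,d\nu_{z;s}\le \frac C\tau,\qquad
\frac{d}{ds}\int R\,d\nu_{z;s}=2\int|Ric|^2d\nu_{z;s}.
$$
The variance of $\nu_{z;s}$ is at most $C\tau$, and hence $\int d(\cdot,z)^2d\nu_{z;s}\le C\tau$. If $0<u<1$ has solved the heat equation for a time $\tau$, then $\operatorname{erf}^{-1}(2u-1)$, and hence $u$, is $C\tau^{-1/2}$-Lipschitz. See \cite[Sections 3--5 and 7]{B1}.

\item[(F2)] The slices of $B(z,r)$ have volume at most $Cr^4$ \cite[Theorem 9.8]{B1}. By (F1), the ball has space-time volume at least $cr^6$. Thus $d$ is doubling.

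\item[(F3)] Near $z$, the flow has bounded geometry at scale $w(z)$. For $r\le cw(z)$, the ball $B(z,r)$ lies in the ordinary parabolic neighborhood of radius $Cr$. In particular $w(z')\le C(w(z)+d(z,z'))$. There is $\e_0>0$ such that $\N_z(r^2)\ge-\e_0$ implies $w(z)\ge cr$. See \cite[Theorem 6.1, Corollary 9.6, Theorem 10.2]{B1}.

\item[(F4)] For every $\e>0$ there is $\delta>0$ with the following properties \cite[Propositions 7.1 and 10.1]{B3}.

(a) If $z$ is $\delta$-pinched at scale $r$, then for $\e r^2\le\tau\le r^2/\e$,
$$
\int\big|\tau(2\Delta f-|\nabla f|^2+R)+f-4-\N_z(r^2)\big|\,d\nu_{z;t_z-\tau}\le\e .
$$
(b) If $z,z'$ are both $\delta$-pinched at scale $r$, with $d(z,z')\le r$ and $|t_z-t_{z'}|\ge\e r^2$, then one of them satisfies $\Theta\le\e$ on $[\e r,r]$.

\item[(F5)] Suppose that $z_i$ is $\delta_i$-pinched at scale $r_i$ and that $\Theta_{z_i}(r_i)\le\delta_i$, where $\delta_i\to0$. Rescale so that $r_i=1$ and $t_{z_i}=0$. Then a subsequence $\mathbb F$-converges, for negative times, to the static flow on a flat cone $\mathbb R^4/\Gamma$ based at its vertex. Here $\Gamma\subset O(4)$ acts freely on $S^3$, and $\N_{z_i}(1)\to-\log|\Gamma|$. Metrics and heat kernels converge smoothly away from the vertex. See \cite[Theorem 9.31]{B2} and \cite[Section 2]{B3}.
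\end{description}

We also use the sharp volume estimate of Fang and Li. Combined with $\e$-regularity, \cite[Theorem 1.6]{FL} with $k=2$ says that the space-time volume satisfies
\begin{equation}\label{FL}
|B(z,r)\cap\{w\le\beta r\}|\le C\beta^4r^6\qquad(\beta>0).
\end{equation}

\section{A Weighted Integral Estimate}\label{int}

The entropy controls the sum $Ric+\nabla^2f$, whereas we need each term separately. Integrations by parts like those below appear in \cite[Section 6]{B3}. The point here is that they tolerate a weight which is a small power of $|\nabla f|$. Put
$$
A=Ric+\nabla^2f,\qquad H=|\nabla^2f|+|\nabla f|^2 .
$$

\begin{lem}\label{korn}
There are universal constants $\alpha\in(0,1/4]$ and $C$ with the following property. Let $f$ be a smooth function on a closed Riemannian 4-manifold. Let $\eta\geq 0$ be Lipschitz, and suppose that $|\nabla\eta||\nabla f|\le\alpha\eta(|\nabla^2f|+b)$ for some function $b\geq0$. Then
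$$
\int\eta\,(H^2+|Ric|^2)e^{-f}d\mu\le C\int\eta\,(|A|^2+b^2)e^{-f}d\mu .
$$
\end{lem}

\begin{proof}
Write $\dv_f=e^f\dv e^{-f}$ and $u=\dv_f\nabla f=\Delta f-|\nabla f|^2$. Let $\|\cdot\|$ be the norm of $L^2(\eta e^{-f}d\mu)$, and put $a=\|\nabla^2f\|$ and $m=\|A\|+\|b\|$. Integrating $\dv_f(\eta|\nabla f|^2\nabla f)$ gives $\||\nabla f|^2\|\le C(a+m)$. Hence also $\|u\|\le C(a+m)$.

The Ricci identity and the contracted Bianchi identity give
$$
\dv_f\nabla^2f=\nabla u+A(\nabla f),\qquad 2\dv_fA=\nabla(u+\operatorname{tr}A).
$$
Pair each with $\eta\nabla f$ and integrate by parts against $e^{-f}d\mu$. We obtain
\begin{align*}
\int\big(\eta|\nabla^2f|^2+\nabla^2f(\nabla\eta,\nabla f)\big)&=\int\big(\eta u^2+u\langle\nabla\eta,\nabla f\rangle-\eta A(\nabla f,\nabla f)\big),\\
\int(u+\operatorname{tr}A)\big(\eta u+\langle\nabla\eta,\nabla f\rangle\big)&=2\int\langle A,\eta\nabla^2f+\nabla\eta\otimes\nabla f\rangle .
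\end{align*}
The first identity gives $a^2\le\|u\|^2+C(a+m)(\alpha a+m)$. The second gives $\|u\|^2\le C(a+m)(\alpha a+m)$. For small $\alpha$ we conclude that $a\le Cm$. Since $Ric=A-\nabla^2f$, the lemma follows.
\end{proof}

For the rest of this section and in the next, fix $\theta\in(0,1)$ and $D\ge1$. Constants may depend on them, and $\delta$ is small in terms of them. Given $z$ and $r\le\delta$, we rescale so that $r=1$ and $t_z=0$. Then $R\ge-1$ at the times considered. We write $K=K_z$, $\nu_s=\nu_{z;s}$, $p=p_z^\delta(r)$ and
$$
q(s)=\int_M\Big|A-\frac g{2|s|}\Big|^2d\nu_s .
$$
By (\ref{mono}), we have $\int_{-2}^{-\theta}q\,ds\le Cp$.

\begin{prop}\label{deep}
For all $\Lambda>0$, $s\in[-2,-\theta]$ and $\beta\in(0,1)$,
\begin{align}
\int_{\{|\nabla f|\ge\Lambda\}}H^2\,d\nu_s&\le C\big(q(s)+\Lambda^{-\alpha}\big),\label{d1}\\
\int_{-2}^{-\theta}\int_{B(z,D)_s\cap\{w\le\beta\}}|Ric|^2\,d\nu_s\,ds&\le C\big(p+\beta^{\alpha/2}\big).\label{d2}
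\end{align}
\end{prop}

\begin{proof}
Let $\psi\ge0$ be Lipschitz on each time slice, and put
$$
h=1+|\nabla f|+\psi,\qquad\eta=\min(1,h/\Lambda)^\alpha .
$$
Since $|\nabla\eta|\le\alpha\eta|\nabla h|/h$, Lemma \ref{korn} applies with $b=|\nabla\psi|$. As $\eta\le1$ and $\eta\le\Lambda^{-\alpha}h^\alpha$, it gives
\begin{equation}\label{d3}
\int_{\{h\ge\Lambda\}}(H^2+|Ric|^2)\,d\nu_s\le Cq(s)+C\Lambda^{-\alpha}\int h^\alpha(1+b^2)\,d\nu_s .
\end{equation}
For $\psi=0$, the last integral is bounded by (F1). This proves (\ref{d1}).

Next take $\psi=\varphi\,w^{-1/2}$, where $\varphi$ is a Lipschitz cutoff of $d(\cdot,z)$ which equals 1 on $B(z,D)$ and vanishes outside $B(z,2D)$. Then $b\le C(1+w^{-3/2})$. By (\ref{FL}), the integral of $w^{-k}$ over $B(z,2D)$ is bounded for each $k<4$. Since $K\le C$ and $6/(2-\alpha)<4$, the functions $h$ and $b^2$ are bounded in $L^2$ and $L^{2/(2-\alpha)}$ respectively, for the measure $d\nu_s\,ds$. By H\"older's inequality, the last integral in (\ref{d3}) has bounded time integral. Taking $\Lambda=\beta^{-1/2}$ proves (\ref{d2}).
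\end{proof}

\section{A Lower Bound for the Conjugate Heat Kernel}\label{heat}

To remove the weight $K$ from (\ref{d2}), we need a lower bound for $K$. We show that the failure of such a bound is paid for by entropy. The last step of the proof is a parabolic version of the logarithmic estimate of Brezis and Gallou\"et \cite{BG}, and it depends on the dimension being 4.

\begin{prop}\label{lower}
There is $c_1>0$ such that the following holds if $\delta$ is small and $p\le\delta$. Let $G\subset[-1,-\theta]$ be measurable. Let $y(t)\in B(z,D)_t$ and $\ell(t)\ge1$ depend measurably on $t\in G$, with
$$
w(y(t))\ge2^{-\ell(t)},\qquad K(y(t))<c_1 .
$$
Then $\int_G\ell(t)^{-1}dt\le Cp$.
\end{prop}

\begin{proof}
Fix $t\in G$, and write $y=y(t)$ and $\varrho=2^{-\ell(t)}$. For $s<t$, put $\Phi(s)=\int K\,d\nu_{y;s}$. Then
\begin{equation}\label{Phi}
\Phi'(s)=\int(\partial_s-\Delta)K\,d\nu_{y;s},\qquad(\partial_s-\Delta)K=2\dv(K\nabla f)+RK .
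\end{equation}

\emph{Step 1: a lower bound at an early time.} We have $W_1(\nu_{y;s},\nu_s)\le D$ at $s=-D^2$. By the gradient estimate in (F1), there is $T=T(D)\ge2$ such that $|\nu_{y;-T}(S)-\nu_{-T}(S)|\le1/2$ for all Borel sets $S$. So $\min(K,K_y)$ has integral at least $1/2$ at time $-T$. By (F1) and (F2), its integral over a set of bounded volume is at least $1/4$. The Schwarz inequality gives $\Phi(-T)\ge c$.

\emph{Step 2: propagation to the time $t-\sigma_0$.} Let $\sigma_0\in(0,1)$, to be fixed below. We have
$$
K^{-1}(\partial_s-\Delta)K=2(2\Delta f-|\nabla f|^2+R)-2\operatorname{tr}A+R .
$$
By (F4)(a) and (\ref{mono}), the right-hand side is at least $-C(1+|f|)-\mathcal E$ on $[-T,-\theta]$. Here $\mathcal E\ge0$, and $\iint\mathcal E\,d\nu_s\,ds$ tends to 0 with $\delta$.

Choose $C_0$ with $K\le C_0/10$ on $[-T,-\theta]$, and put $\omega(u)=u\log(C_0/u)$. Then $(1+|f|)K\le C\omega(K)$, and $\omega$ is concave. For $s\le t-\sigma_0$, Jensen's inequality and the bound $K_y\le C\sigma_0^{-2}$ give
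$$
\Phi'\ge-C\omega(\Phi)-C\sigma_0^{-2}\int\mathcal E\,d\nu_s .
$$
Along a positive solution of $u'=-C\omega(u)$, the function $\log\log(C_0/u)$ grows linearly. By comparison and Step 1, there is $c_1>0$, \emph{independent of $\sigma_0$}, such that
\begin{equation}\label{s2}
\Phi(t-\sigma_0)\ge4c_1
\end{equation}
provided $\delta$ is small in terms of $\sigma_0$.

\emph{Step 3: small scales.} Define $F$ on $M\times[-2,-\theta]$ to be $KH$ where $q(s)|\nabla f|^\alpha\ge1$, and zero elsewhere. Note that $F$ does not depend on $y$. By (\ref{d1}) with $\Lambda=q(s)^{-1/\alpha}$,
\begin{equation}\label{F}
\iint F^2\,d\mu\,ds\le Cp .
\end{equation}
For $s=t-\sigma$ with $0<\sigma\le\sigma_0$, put
$$
\Lambda=\sigma^{-1/4},\qquad X=(1-\Lambda/|\nabla f|)_+\,K\nabla f .
$$
Then $|K\nabla f-X|\le C\Lambda$. Also $|\dv X|\le CKH$, and $X$ vanishes where $|\nabla f|\le\Lambda$. By (F1), $\int|\nabla K_y|\,d\mu\le C\sigma^{-1/2}$. Integrating the term $\dv(K\nabla f-X)$ by parts in (\ref{Phi}), we get
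$$
\Phi'(s)\ge-C\sigma^{-3/4}-C\int_{\{|\nabla f|\ge\Lambda\}}KH\,d\nu_{y;s}.
$$
If $q(s)\Lambda^\alpha\ge1$, the last integral is at most $\int F\,d\nu_{y;s}$. Otherwise, (\ref{d1}) and the bound $\int K_y^2\,d\mu\le C\sigma^{-2}$ show that it is at most $C\Lambda^{-\alpha/2}\sigma^{-1}$. In both cases,
\begin{equation}\label{s3}
\Phi'(s)\ge-C\sigma^{\alpha/8-1}-C\int F\,d\nu_{y;s}.
\end{equation}
We now fix $\sigma_0$ so that $\int_0^{\sigma_0}C\sigma^{\alpha/8-1}d\sigma\le c_1$, and then fix $\delta$.

The function $K$ is a bounded solution of the conjugate heat equation on a two-sided parabolic neighborhood of $y$ of radius $c\varrho$. By (F3) and interior estimates, $|K-K(y)|\le C\varrho^{-1}d(\cdot,y)$ on $M\times[t-1,t]$. Hence $|\Phi(t-\sigma)-K(y)|\le C\sqrt\sigma/\varrho$ by (F1). Since $K(y)<c_1$, there is a constant $\kappa\in(0,\sigma_0)$ with $\Phi(t-\kappa\varrho^2)\le2c_1$. Comparing this with (\ref{s2}) and (\ref{s3}), we conclude that
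\begin{equation}\label{pot}
\int_{t-1}^{t-\kappa\varrho^2}\int_MF\,d\nu_{y;s}\,ds\ge c .
\end{equation}

\emph{Step 4: integration over $G$.} Define
$$
U(\cdot,s)=\int_{\{t\in G\,:\ \kappa4^{-\ell(t)}\le t-s\le1\}}K_{y(t)}(\cdot,s)\,\frac{dt}{\ell(t)} .
$$
By (\ref{pot}), $\int_G\ell^{-1}dt\le C\iint FU\,d\mu\,ds$. By (F1),
$$
\int_MK_{y(t)}K_{y(t')}\,d\mu_{g(s)}\le C\max(t-s,t'-s)^{-2}.
$$
Using $2\ell(t)^{-1}\ell(t')^{-1}\le\ell(t)^{-2}+\ell(t')^{-2}$ and symmetry, we find
$$
\iint U^2d\mu\,ds\le C\int_G\frac1{\ell(t)^2}\int_{\kappa4^{-\ell(t)}}^1\int_0^\infty\frac{d\sigma'\,d\sigma}{\max(\sigma,\sigma')^2}\,dt\le C\int_G\frac{dt}{\ell(t)} .
$$
The Schwarz inequality and (\ref{F}) complete the proof.
\end{proof}

We return to the original scale and state the main result of this section.

\begin{thm}\label{cost}
For all $\theta\in(0,1)$ and $D\ge1$, there are $\delta,C$ with the following property. Let $z$ be any point, $r\le\delta$ and $\beta\in(0,1)$. Let $G\subset[t_z-r^2,t_z-\theta r^2]$ and $\ell:G\to[1,\infty)$ be measurable, and suppose that
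$$
\int_{B(z,Dr)_t\cap\{2^{-\ell(t)}r\le w\le\beta r\}}|Ric|^2\,d\mu\ge\frac1{\ell(t)}\qquad(t\in G).
$$
Then
$$
\frac1{r^2}\int_G\frac{dt}{\ell(t)}\le C\big(p_z^\delta(r)+\beta^{\alpha/2}\big).
$$
\end{thm}

\begin{proof}
The left-hand side is at most 1, so we may assume that $p_z^\delta(r)\le\delta$. Rescale as before. The times at which $K\ge c_1$ on the whole domain of integration are controlled by (\ref{d2}). At each other time, choose a point of that domain with $K<c_1$, and apply Proposition \ref{lower}. Here and below, choices are made measurably in $t$; this is possible because the conditions involved are Borel.
\end{proof}

\section{Flat Cones and Their Number}\label{cone}

The results of this section follow the pattern of \cite[Section 8]{CN}. Closely related statements for the Ricci flow appear in \cite{FL,Fl}.

\begin{defn}
A point $(x,t)$ is the center of a $\zeta$-neck of size $a$ if the following holds. There are a non-trivial group $\Gamma\subset O(4)$, acting freely on $S^3$ with $|\Gamma|\le e^Y$, and an embedding of $\{\zeta<|\xi|<\zeta^{-1}\}/\Gamma$ into $M$ which maps a point with $|\xi|=1$ to $x$. Under this embedding, $a^{-2}g(t)$ is $\zeta$-close to the flat metric in $C^{[1/\zeta]}$.
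\end{defn}

\begin{lem}\label{neck}
There is $c_0>0$ such that for every $\zeta>0$ there is $\delta>0$ with the following property. Suppose that $z$ is $\delta$-pinched at scale $r$, with $w(z)\le\delta r$ and $\Theta_z(r)\le\delta$. If $r\le d(y,z)\le2r$ and $|t_y-t_z|\le\delta r^2$, then $w(y)\ge c_0r$, and $y$ is the center of a $\zeta$-neck of size between $c_0r$ and $r/c_0$.
\end{lem}

\begin{proof}
Consider a sequence of such configurations with $\delta\to0$, rescaled so that $r=1$ and $t_z=0$. It suffices to prove the conclusion along a subsequence. By (F5), we have convergence to a cone $\mathbb R^4/\Gamma$. By (F3), $\Gamma$ is non-trivial. We identify compact subsets of the punctured cone with their images. Call a sequence of probability measures \emph{tight} if such compact sets eventually carry mass arbitrarily close to 1.

We claim that $\nu_{y;s}$ is tight for each $s\in[-5,0)$. The measures $\nu_{z;-5}$ are tight, and $W_1(\nu_{y;-4},\nu_{z;-4})\le2$. By the variance bound and the gradient estimate in (F1), a set of small $\nu_{z;-5}$-measure has small $\nu_{y;-5}$-measure. This proves the claim for $s=-5$.

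Let $s>-5$. Since $R\ge-o(1)$, the maximum principle gives
$$
\int_MK_{(x,s)}(\cdot,-5)\,d\mu_{g(s)}(x)\le1+o(1).
$$
On the cone, the same integral equals 1. So for each compact $Q$ and each $\e>0$, there is a compact $Q'$ such that the part of the integral with $x\notin Q'$ is eventually at most $\e$ on $Q$. The semigroup property and (F1) now give
$$
\nu_{y;-5}(Q)\le\nu_{y;s}(Q')+C|s|^{-2}\e\vol(Q),
$$
which proves the claim.

Therefore $\nu_{y;s}$ subconverges to a heat flow of probability measures on the cone, with variance at most $C|s|$. This is the heat kernel based at some point $\xi$ at time 0. The Wasserstein distances converge, so $1\le d(y,z)\le2$ implies $1/2\le|\xi|\le C$. By pseudolocality \cite[Section 10]{P}, the smooth convergence on the punctured cone extends up to the time $t_y$, and $w\ge c$ near $\xi$. Finally, for each $s<0$ we eventually have $d(y,(\xi,s))\le C\sqrt{|s|}$. So $y$ converges to $\xi$ by (F3), and the conclusion follows.
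\end{proof}

We recall how necks are joined, as in \cite{AC} and \cite[Section 8]{CN}. Since $\Gamma$ is non-trivial, the vertex of the cone is detected by the injectivity radius. Hence, if the center of one $\zeta$-neck lies in the region $1/2\le|\xi|\le2$ of another, the transition map tends to a homothety of punctured cones as $\zeta\to0$. For small $\zeta$ one can therefore interpolate between successive charts. The centers of $\zeta$-necks are then contained in disjoint \emph{tubes} $S^3/\Gamma\times I$. On each tube, the metric divided by the square of a smooth function comparable to the size of the necks is uniformly $C^4$-close to the round cylinder. The size increases along a tube, so a tube cannot close up.

We fix $\zeta_0=\zeta_0(Y)$ for which this holds, and let $\delta_0$ be the corresponding constant in Lemma \ref{neck}.

From now on, $\U$ denotes either $M\times[1/2,1]$, under the assumption $\vol_{g(t)}\le V$, or a closed ball contained in $M\times[1/2,1]$. In the first case, constants may also depend on $V$. By (F2), (F3) and (\ref{FL}),
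\begin{equation}\label{cover}
\U\cap\{w\le r\}\ \text{ is covered by at most $Cr^{-2}$ balls of radius $r/2$.}
\end{equation}

\begin{defn}
Let $\varrho\le r_0\le\delta_0$. A pair $(z,\varrho)$ is called $r_0$-tame if $z\in\U$, $w(z)\le\varrho$, and $\Theta_z\le\delta_0$ on $[\varrho,r_0]$.
\end{defn}

\begin{prop}\label{count}
There are constants $D_0\ge1$ and $C$ such that, for each $r_0\le\delta_0$, there is a function $N\geq0$ with $\int_{\mathbb R}N\,dt\le C$ and the following property. Any family of $r_0$-tame pairs $(z_k,\varrho_k)$ with
$$
|t_{z_k}-t|\le2\varrho_k^2,\qquad d(z_k,z_l)\ge D_0\max(\varrho_k,\varrho_l)\quad(k\ne l)
$$
has at most $N(t)$ members.
\end{prop}

\begin{proof}
Use (\ref{cover}) with $r=r_0$. Each $z_k$ lies in a ball whose center has time within $3r_0^2$ of $t$. The number of such balls has bounded integral in $t$. So it suffices to bound the number of $z_k$ in a single ball.

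For two such points, let $r$ be the power of 2 with $r\le d(z_k,z_l)<2r$. If $D_0$ is large, then
$$
w(z_k)\le\delta_0r,\quad\Theta_{z_k}(r)\le\delta_0,\quad|t_{z_k}-t_{z_l}|\le\delta_0r^2,\quad w(z_l)<c_0r .
$$
By Lemma \ref{neck}, $z_k$ is not $\delta_0$-pinched at scale $r$. By (\ref{tele}), the distances from any one point to the others therefore lie in at most $m=m(Y)$ dyadic intervals.

In a doubling space, a finite set with this property has at most $C^m$ points. Indeed, if its diameter is $\Delta>0$, split it into $C$ subsets of diameter less than $\Delta/4$. Each point is at distance at least $\Delta/2$ from some other point. Hence each subset has the same property with $m-1$, and we conclude by induction.
\end{proof}

\section{Non-Concentration of the Ricci Curvature}\label{conc}

\begin{defn}
Let $z\in\U$, $w(z)\le\varrho$ and $L\ge1$. A time $t$ is called $L$-active at $(z,\varrho)$ if
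$$
\int_{B(z,\varrho)_t\cap\{2^{-L}\varrho\le w\le\varrho\}}|Ric|^2\,d\mu\ge\frac1L .
$$
\end{defn}

This forces $|t-t_z|\le\varrho^2$, and the condition becomes weaker as $L$ increases. We first treat tame pairs, using the harmonic series.

\begin{prop}\label{tame}
For every $\e>0$ there is $J_0$ with the following property. Let $r_0\le\delta_0$ be a power of 2. Let $E$ be the set of times which are $J^{3/4}$-active at an $r_0$-tame pair $(z,2^{-J}r_0)$ for some integer $J\ge J_0$. Then $|E|\le\e$.
\end{prop}

\begin{proof}
Put $r_j=2^{-j}r_0$. For $t\in E$, choose such $z(t)$ and $J(t)$, and a point $y(t)\in B(z(t),r_{J(t)})_t$. For $0\le j\le J(t)$, put
$$
P(t,j)=\{t'\in E\cap[t,t+r_j^2)\ :\ d(y(t),y(t'))<(D_0+2)r_j\}.
$$
Let $\theta>0$ be small. Call $t$ \emph{sparse} if $|P(t,j)|\le2\theta r_j^2$ for some $j=j(t)\le J(t)$.

We claim that the sparse times have measure at most $C\theta$, with $C$ independent of $\theta$. By Lusin's theorem, it suffices to consider a compact set of sparse times on which $j$ and $y$ are continuous. Select times $t_1,t_2,\dots$ from it as follows. Among the times not yet covered by the sets $P(t_k,j(t_k))$, take those with the least $j$, and among these the earliest. By doubling, the process stops.

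Write $\varrho_k=r_{j(t_k)}$ and $I_k=[t_k+\varrho_k^2/2,\,t_k+\varrho_k^2)$. Suppose that $k<l$ and that $I_k$ meets $I_l$. Then $t_l<t_k+\varrho_k^2$. We also have $t_l>t_k$: this follows from the selection rule if $\varrho_l=\varrho_k$, and from $\varrho_l^2\le\varrho_k^2/4$ otherwise. Since $t_l\notin P(t_k,j(t_k))$, we get $d(z(t_k),z(t_l))\ge D_0\varrho_k$. The pairs $(z(t_k),\varrho_k)$ are tame. By Proposition \ref{count}, each time $t$ lies in at most $N(t)$ of the intervals $I_k$. Hence $\sum\varrho_k^2\le C$, and the claim follows.

Let $E^*$ be the set of non-sparse times. For $t'\in E$ and $j\ge J_0/2$, let $G(t',j)$ be the set of $t\in E^*$ such that
$$
J(t)/2\le j\le J(t)-J(t)^{3/4},\qquad t'\in P(t,j),\qquad t'\ge t+\theta r_j^2 .
$$
We apply Theorem \ref{cost} at the point $y(t')$, with
$$
r=r_j,\qquad D=D_0+4,\qquad\beta=2^{-\sqrt j},\qquad\ell(t)=2(J(t)-j).
$$
We have $r_j\le\delta$ if $J_0$ is large in terms of $\theta$. The integral hypothesis holds because $t$ is $J(t)^{3/4}$-active and $J(t)-j\ge J(t)^{3/4}\ge\sqrt j$. Summing over $j$ and using (\ref{tele}), we get
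$$
\sum_j\frac1{r_j^2}\int_{G(t',j)}\frac{dt}{J(t)-j}\le C(\theta).
$$
Integrate over $t'\in E$. For $t\in E^*$ and $j$ in the above range, the set of $t'$ with $t\in G(t',j)$ has measure at least $\theta r_j^2$. Therefore
$$
\theta\int_{E^*}\ \sum_{J(t)/2\le j\le J(t)-J(t)^{3/4}}\frac{1}{J(t)-j}\ dt\le C(\theta).
$$
The sum is at least $c\log J_0$. Thus $|E|\le C\theta+C(\theta)/\log J_0$. We choose first $\theta$ and then $J_0$.
\end{proof}

The next lemma says that tameness can only be lost through activity.

\begin{lem}\label{act}
There are constants $C_1,L_1\geq1$ and $c>0$ with the following property. Suppose that $z\in\U$, $r\le c$ and $\Theta_z(r)\ge\delta_0$. Let $\varrho$ be the power of 2 in $[C_1r,2C_1r)$. Then $w(z)\le\varrho$, and the times in $[t_z-\varrho^2,t_z]$ which are $L_1$-active at $(z,\varrho)$ have measure at least $c\varrho^2$.
\end{lem}

\begin{proof}
Rescale so that $r=1$ and $t_z=0$. Consider the measure $d\nu_{z;s}\,ds$ on $M\times[-1,-1/2]$. By (F1), the integral of $R$ is at least $\delta_0/2$, and that of $R^2$ is at most $C$. By (F1) and (\ref{FL}), the set where $d(\cdot,z)\ge\Lambda$ or $w\le1/\Lambda$ has arbitrarily small measure for large $\Lambda$. Where $w\ge\Lambda$, we have $|R|\le C\Lambda^{-2}$. So for some $\Lambda=\Lambda(Y)$, the integral of $R$ over
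$$
\Omega=B(z,\Lambda)\cap\{1/\Lambda\le w\le\Lambda\}
$$
is at least $\delta_0/4$. At these times, $R$ and $K_z$ are bounded on $\Omega$, and the slices $\Omega_s$ have bounded volume. Hence $\int_{\Omega_s}|Ric|^2d\mu\ge c$ for a set of times of measure at least $c$. Since $\Omega$ is non-empty, (F3) gives $w(z)\le C\Lambda$. It remains to take $C_1$, and then $L_1$, large.
\end{proof}

We now remove the tameness assumption. Call a time \emph{bad at level $n$} if it is $n^{2/3}$-active at $(z,2^{-n})$ for some $z$.

\begin{prop}\label{bad}
For every $\e>0$ there is $n_0$ such that the times which are bad at some level $n\ge n_0$ have measure at most $C\e$.
\end{prop}

\begin{proof}
Take $J_0$ from Proposition \ref{tame}, with $J_0^{3/4}\ge L_1$. Put $\lambda=2^{-J_0}/2C_1$, enlarging $J_0$ so that Lemma \ref{act} applies to radii $r\le\lambda$. Take $\delta\le\delta_0$ from (F4)(b), applied with $\min(\e,\lambda,\delta_0)$. Fix a finite list of at least $Y/\delta\e$ radii $r\le\delta$, all powers of 2, for which the intervals $[\delta r^2,r^2/\delta]$ are disjoint. Finally, choose $n_0$ so large that, whenever $r_0$ is in the list and $2^{-n}=2^{-J}r_0$ with $n\ge n_0$, we have
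$$
J\ge J_0,\qquad J^{3/4}\ge n^{2/3},\qquad 4^{-J}\le\e .
$$

For each time $t$ under consideration, choose $z(t)$ and $n(t)\ge n_0$ which make it bad. A point fails to be $\delta$-pinched at no more than $Y/\delta$ radii of the list. So there is $r_0$ in the list such that $z(t)$ is $\delta$-pinched at scale $r_0$, except for a set of times of measure at most $\e$. We discard these times.

Next we discard the times for which $\Theta_{z(t)}>\delta_0$ somewhere in $[\lambda r_0,r_0]$. Use (\ref{cover}) with $r=r_0$. By (F4)(b), two such points $z(t)$ in the same ball have times differing by less than $\e r_0^2$. The corresponding $t$ thus lie in an interval of length $3\e r_0^2$. So we have discarded a set of measure at most $C\e$.

Let $t$ be a remaining time, and let $E$ be the set in Proposition \ref{tame}. If $(z(t),2^{-n(t)})$ is $r_0$-tame, then $t\in E$. Otherwise there is a largest $r\in[2^{-n(t)},\lambda r_0]$ with $\Theta_{z(t)}(r)\ge\delta_0$. Let $\varrho$ be as in Lemma \ref{act}. Then $\varrho\le2^{-J_0}r_0$ and $(z(t),\varrho)$ is $r_0$-tame. Hence $E$ fills a definite proportion of $[t-2\varrho^2,t+2\varrho^2]$. By the Hardy-Littlewood maximal inequality, such times have measure at most $C|E|\le C\e$.
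\end{proof}

We arrive at our main estimate.

\begin{thm}\label{key}
For every $\e>0$ there are $r_1>0$ and $C_\e<\infty$ such that the following hold for all $t\in[1/2,1]$ outside a set of measure at most $\e$.
\begin{itemize}
\item[(i)] $\Theta_z(r)\le\delta_0$ for all $z\in\U_t$ and $r\le r_1$.
\item[(ii)] There are at most $C_\e$ points $x_k\in\U_t$ such that every $y\in\U_t$ with $w(y)\le r_1$ satisfies, for some $k$,
$$
w(x_k)\le w(y),\qquad d(x_k,y)<D_0\,w(y).
$$
\item[(iii)] For $r\le r_1$, the set $\U_t\cap\{w\le r\}$ has volume at most $C_\e r^4$, and
$$
\int_{\U_t\cap\{w\le r\}}|Ric|^2\,d\mu\le C_\e|\log r|^{-1/6}.
$$
\end{itemize}
\end{thm}

\begin{proof}
It suffices to find an exceptional set of measure at most $C\e$. Take $n_0$ from Proposition \ref{bad}, with $n_0^{2/3}\ge L_1$, and discard the times which are bad at some level $n\ge n_0$. Let $r_1\le\delta_0$ be small in terms of $n_0$. If (i) fails at $t$, then Lemma \ref{act} shows that the discarded times fill a definite proportion of an interval ending at $t$. By the maximal inequality, we may discard such $t$ as well. We also discard the times with $N(t)>1/\e$, where $N$ is given by Proposition \ref{count} with $r_0=r_1$.

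For (ii), choose the $x_k$ successively. Each minimizes $w$ among the points $y$ for which the conclusion does not yet hold. The pairs $(x_k,w(x_k))$ are tame by (i), and are separated as in Proposition \ref{count}. So there are at most $1/\e$ of them.

The volume bound in (iii) follows from (ii) and (F2). Now let $m$ be large, and consider the points $y\in\U_t$ with
$$
2^{-(m+1)^2}<D_0\,w(y)\le2^{-m^2},\qquad w(y)\le r_1 .
$$
They satisfy $w(y)\ge2^{-m^2-m^{4/3}}$, and they lie in those balls $B(x_k,2^{-m^2})$ for which $w(x_k)\le2^{-m^2}$. Since $t$ is not bad at level $m^2$, they contribute at most $\e^{-1}m^{-4/3}$ to the integral. Summation over $m$ proves (iii).
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{pfA}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{key} with $\U=M\times[1/2,1]$ and $\e=1/4$, and fix a time $t$ at which it holds. Let $Z$ be the set of points at time $t$ which are not centers of $\zeta_0$-necks of size comparable to $w$. We claim that $Z$ is covered by a bounded number of sets of the form
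\begin{equation}\label{body}
B(x,r)_t\cap\{w\ge cr\}.
\end{equation}

This is clear for the points with $w\ge\delta_0r_1/2D_0$, by (F2) and the volume bound. For any other point $y$, take $x_k$ as in (ii). If $d(x_k,y)<2w(x_k)/\delta_0$, then $y$ lies in a set (\ref{body}) depending only on $k$, because $w(y)\ge w(x_k)$. Otherwise, let $r$ be the power of 2 with $r\le d(x_k,y)<2r$. Then
$$
w(x_k)\le\delta_0r,\qquad\Theta_{x_k}(r)\le\delta_0,\qquad r/D_0\le w(y)\le Cr .
$$
If $x_k$ is $\delta_0$-pinched at scale $r$, then $y\notin Z$ by Lemma \ref{neck}. By (\ref{tele}), only boundedly many pairs $(k,r)$ remain, and each gives one set (\ref{body}). This proves the claim.

Choose a smooth function $\tilde w$ comparable to $w$, with $|\nabla^k\tilde w|\le Cw^{1-k}$ for $k\le4$. By (F3), the metric $\hat g=\tilde w^{-2}g(t)$ has bounded curvature and injectivity radius bounded below. By the claim, (F2) and (F3), the set $Z$ lies in a bounded number of unit balls of $\hat g$.

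Outside a bounded neighborhood of $Z$, the manifold is covered by the tubes of Section \ref{cone}. We may choose $\tilde w$ so that $\hat g$ is close to the round cylinder on them. The ends of the tubes lie in that neighborhood, so their number is bounded. Using a cutoff function, make $\hat g$ exactly cylindrical on each long tube away from its ends, and then shorten the cylindrical part to length 1. This does not change the diffeomorphism type. The result is a metric on $M$ with bounded curvature, bounded volume, and injectivity radius bounded below. All bounds depend only on $Y$ and $V$, so Cheeger's finiteness theorem \cite{Ch} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
At the times given by Theorem \ref{key}, we have $\int_M|Ric|^2d\mu\le C_\e+Cr_1^{-4}V$. The Euler characteristic $\chi(M)$ is bounded by Theorem \ref{A}. The result follows from the Chern-Gauss-Bonnet formula
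$$
\int_M|Rm|^2d\mu=32\pi^2\chi(M)+\int_M(4|Ric|^2-R^2)\,d\mu .
$$
\end{proof}

The same argument gives a local result with no assumption on the volume. It is the analogue of \cite[Theorem 1.1]{Fl}, where the K\"ahler condition was expected to be necessary. Note that we assume the entropy bound at all points, whereas \cite{Fl} assumes it only at the center.

\begin{thm}\label{local}
Let $g(t)$ be $Y$-non-collapsed, let $t_z\ge3/4$, and put $r=1/100$. For all $t$ outside a set of measure at most $\e$, there is an open set $\Omega_t$, with $B(z,r)_t\subset\Omega_t\subset B(z,2r)_t$, which has one of $C(Y,\e)$ diffeomorphism types.
\end{thm}

\begin{proof}
Apply Theorem \ref{key} to the closed ball of radius $3r$ about $z$. By (ii) and the pigeonhole principle, there are $c=c(Y,\e)>0$ and $a\in[r,2r-c]$ such that $w\ge c$ on the collar $\{a\le d(\cdot,z)\le a+c\}$ at time $t$. This collar has Riemannian width at least $c$. By \cite{CG}, we can choose $\Omega_t$ with smooth boundary of bounded geometry inside the collar. Shortening the tubes in $\Omega_t$ as above, we obtain a compact manifold with boundary which has bounded geometry and bounded volume. Such manifolds have finitely many diffeomorphism types.
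\end{proof}

\section{Obstructions without Curvature Assumptions}\label{obs}

Let $g(t)$, $t\in[0,\infty)$, now be an unnormalized Ricci flow on $M$. Put
$$
v(t)=\vol_{g(t)},\qquad \D(t)=v(t)^{-1/4}\operatorname{diam}_{g(t)},\qquad \rho=R+\frac2t\ge0 .
$$
Thus $\D$ is the diameter along the normalized flow of unit volume. We have
\begin{equation}\label{ev}
\frac{d}{dt}\log\frac{v}{t^2}=-\frac1v\int_M\rho\,d\mu,\qquad
\Big(\partial_t-\Delta+\frac2t\Big)\rho=2\Big|Ric+\frac g{2t}\Big|^2 .
\end{equation}
In particular, $v_\infty=\lim_{t\to\infty}v/t^2$ exists. If $\Y(M)<0$, then $v^{1/2}\min R\le\Y(M)$ \cite[Section 3]{Is}. Hence, as long as the flow exists,
\begin{equation}\label{vY}
v(t)\ge\Y(M)^2t^2/4 .
\end{equation}

\begin{thm}\label{imm}
Assume either that $\limsup_{t\to\infty}\D(t)<\infty$, or that $\Y(M)<0$ and $\liminf_{t\to\infty}\D(t)<\infty$. Then
$$
\liminf_{t\to\infty}\int_M\Big|Ric+\frac g{2t}\Big|^2d\mu_{g(t)}=0 .
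$$
\end{thm}

\begin{proof}
Put $r(t)^2=\min(t/2,v(t)^{1/2})$. We first find times $t_i\to\infty$ such that $\D(t_i)$ is bounded and the ratio of the values of $v/t^2$ at $t_i+r(t_i)^2$ and at $t_i$ tends to 1.

If $v_\infty>0$, any sequence with $\D(t_i)$ bounded will do. If $v_\infty=0$, then by (\ref{vY}) we are in the first case of the hypothesis, and $r(t)^2=v(t)^{1/2}=o(t)$. If no such sequence existed, there would be $c<1$ with $v(t+v(t)^{1/2})\le c\,v(t)$ for all large $t$. By iteration, the volume would tend to zero in finite time, which is impossible.

Write $r_i=r(t_i)$. For large $i$ we have $1\le v(t_i)/r_i^4\le4v_\infty+2$, so the diameter at time $t_i$ is at most $Cr_i$. Bamler's volume bound \cite[Theorem 8.1]{B1} states that
$$
\vol B_{g(t_i)}(x,\Lambda r_i)\le C\exp\big(\N_{(x,t_i)}(r_i^2)+C\Lambda^2\big)\,r_i^4\qquad(\Lambda\ge1).
$$
Hence $\N_{(x,t_i)}(r_i^2)\ge-C$ for all $x$. For fixed $s$, we also have
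$$
(\partial_t-\Delta_x)\N_{(x,t)}(t-s)\ge-\frac2{t-s}
$$
by \cite[Theorem 5.9]{B1}. Apply the maximum principle with $s=t_i-r_i^2$. It shows that the flows on $[t_i,t_i+r_i^2]$, rescaled to the interval $[0,1]$, satisfy the hypotheses of Theorem \ref{A}. The constants $Y,V$ depend only on upper bounds for $\D(t_i)$ and $v_\infty$.

For each rescaled flow, choose a time in $[1/2,3/4]$ at which Theorem \ref{key} holds with $\e=1/8$. By the first identity in (\ref{ev}), the space-time integral of $\rho$ tends to 0. Fix a small $r>0$. Near the set $\{w\ge r\}$, all derivatives of $\rho$ are bounded, by (F3). So $\rho$ and its derivatives tend to 0 uniformly on this set. By the second identity in (\ref{ev}), so does $Ric+g/2t$. By Theorem \ref{key}(iii), the set $\{w\le r\}$ contributes at most $C|\log r|^{-1/6}$ to the integral. The integral is scale invariant, so we conclude by letting $i\to\infty$ and then $r\to0$.
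\end{proof}

\begin{cor}\label{HT}
Under the hypotheses of Theorem \ref{imm}, let $M$ be oriented, with signature $\tau(M)$. Then there are times $t_i\to\infty$ such that
\begin{equation}\label{GB}
2\chi(M)\pm3\tau(M)=\lim_{i\to\infty}\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{R^2}{24}\Big)d\mu_{g(t_i)} .
\end{equation}
In particular, $2\chi(M)-3|\tau(M)|\ge v_\infty/24\pi^2$.
\end{cor}

\begin{proof}
For any metric, the two sides of (\ref{GB}) differ by a constant multiple of the squared $L^2$ norm of the trace-free Ricci curvature. This tends to 0 along the sequence given by Theorem \ref{imm}. Along the same sequence, $\int R^2d\mu\to4v_\infty$.
\end{proof}

The next corollary applies to every homeomorphism type, whether or not it is spin or simply connected.

\begin{cor}
Given $D<\infty$ and an integer $\chi$, only finitely many closed smooth 4-manifolds with Euler characteristic $\chi$ admit a Ricci flow on $[0,\infty)$ with $\limsup\D(t)<D$.
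\end{cor}

\begin{proof}
Corollary \ref{HT}, applied to the orientable double cover if necessary, gives $v_\infty\le48\pi^2\chi$. So the constants $Y,V$ in the proof of Theorem \ref{imm} depend only on $D$ and $\chi$. Now apply Theorem \ref{A}.
\end{proof}

\begin{cor}\label{sw}
Let $X$ be a closed symplectic 4-manifold with $b^+(X)\ge2$ and $c_1^2(X)>0$. Let $M=X\#k\overline{\mathbb CP^2}$ with $k>c_1^2(X)/3$. Then every solution to the normalized Ricci flow on $M$ either becomes singular in finite time or has diameter tending to infinity.
\end{cor}

\begin{proof}
By LeBrun's Seiberg-Witten estimates \cite{L} (see also \cite[Section 4]{Is}), we have $\Y(M)<0$, and every metric on $M$ satisfies
$$
\frac1{4\pi^2}\int_M\Big(2|W^+|^2+\frac{R^2}{24}\Big)d\mu\ge\frac23c_1^2(X).
$$
Suppose that a normalized solution exists for all time and that its diameter does not tend to infinity. The normalized time is a constant multiple of $\int v^{-1/2}dt$. So by (\ref{vY}), the unnormalized flow also exists for all time. Corollary \ref{HT} then gives
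$$
c_1^2(X)-k=2\chi(M)+3\tau(M)\ge\tfrac23c_1^2(X),
$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
As in \cite[Section 6]{Is}, we use the examples of Braungardt and Kotschick. Put $\chi_h=(\chi+\tau)/4$. By \cite[Corollary 1]{BK}, there are $\ell$-tuples of homeomorphic, pairwise non-diffeomorphic, simply connected non-spin surfaces with ample canonical bundle, whose ratios $c_1^2/\chi_h$ are dense in $[4,8]$. Choose a tuple with $c_1^2\le5\chi_h$ and $\chi_h$ large. On each member, the normalized flow from a suitable K\"ahler metric converges to an Einstein metric \cite{Cao}.

By \cite[Theorem 4]{BK}, there are infinitely many simply connected symplectic 4-manifolds $X$ with the same $\chi_h$ and with $c_1^2(X)=8\chi_h$. Infinitely many of them remain distinct after blowing up. Blow each one up $k=8\chi_h-c_1^2$ times. By Freedman's classification \cite{Fr}, the resulting manifolds are homeomorphic to the chosen surfaces. Since $k\ge3\chi_h>c_1^2(X)/3$, Corollary \ref{sw} applies to all of them.
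\end{proof}

\section{Concluding Remarks}\label{rem}

We have seen that the smooth structure of a 4-manifold is determined, up to finitely many possibilities, by the entropy, volume and lifetime of a Ricci flow on it. We have not been able to exclude the second alternative in Theorem \ref{C}. It is natural to expect that every Ricci flow on the manifolds of Corollary \ref{sw} becomes singular in finite time. A counterexample would have to develop collapsed regions as $t\to\infty$, and our estimates lose their uniformity there.

Our proof also gives no useful dependence of the constant in Theorem \ref{B} on $\e$. The example of $S^2\times T^2$ suggests that the times with $\int_M|Rm|^2d\mu>\Lambda$ might always have measure at most $C(Y,V)/\Lambda$. It would be interesting to know whether this is true.

\end{document}
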